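\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\inv}{^{-1}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}

\title{Smooth cohomology and local rigidity of the mapping class group
action on the $\SU(n)$ moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Take a surface whose genus is large compared to $n$, and the moduli space of
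flat $\SU(n)$ connections on it in the coprime case. We show that the mapping
class group has no first cohomology with coefficients in the smooth functions
or in the smooth vector fields on this space. We also show that the action is
locally rigid: every nearby smooth action is smoothly conjugate to it.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary
component, and let $\Gamma$ be its mapping class group. Put $G=\SU(n)$,
$n\geq2$, fix a generator $\zeta$ of the center of $G$, and denote by $M$ the
moduli space of flat $G$-connections on $\Sigma$ with boundary holonomy
$\zeta$. This is a closed, connected and simply connected symplectic manifold
\cite{AB}, on which $\Gamma$ acts by symplectomorphisms. We prove that there
is a number $g_0(n)$ such that the following two theorems hold for
$g\geq g_0(n)$.

\begin{theorem}\label{thm:coh}
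The groups $H^1(\Gamma,C^\infty(M))$ and $H^1(\Gamma,\Vect(M))$ vanish.
\end{theorem}

\begin{theorem}\label{thm:rigid}
The action of $\Gamma$ on $M$ is locally rigid. More precisely, there is an
integer $l$ such that any homomorphism
$\sigma\colon\Gamma\to\Diff^\infty(M)$ which is sufficiently $C^l$-close to
the standard action on a finite generating set has the form
$\sigma(\gamma)=\varphi\gamma\varphi\inv$, where $\varphi$ is a $C^\infty$
diffeomorphism, $C^1$-close to the identity.
\end{theorem}

The perturbation $\sigma$ is not assumed to preserve a symplectic form or a
volume. Along the way we show that $H^1(\Gamma,C^\infty(M,E))$ is
finite-dimensional for every $\Gamma$-equivariant vector bundle $E$. The bound
$g_0(n)$ is computable but large, and we do not estimate it. Small genus and
the singular moduli spaces are not covered by our arguments.

The proof has two halves. Section~\ref{sec:high} concerns high frequencies.
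Every non-zero covector of $M$ is sent to infinity by the powers of some Dehn
twist, and we show that the different ways of doing this are homotopic. This
gives Sobolev estimates without loss of derivatives, and reduces
Theorem~\ref{thm:rigid} to Theorem~\ref{thm:coh}.
Sections~\ref{sec:twist} and~\ref{sec:average} concern the vanishing. A
cocycle with values in vector fields determines a variation of the trace
function of each non-separating curve. The obstruction to realizing all these
variations by one vector field is a $2$-cocycle on the compact group $G$, and
integration over $G$ removes it. Both halves depend on
Section~\ref{sec:handles}, which says that in large genus one may compute as
if there were spare handles with trivial holonomy.

\section{Motivation}

Andersen and Villemoes \cite{AV1} proved that the first cohomology of the
mapping class group with coefficients in the algebraic functions on the
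$\mathrm{SL}_2(\C)$ moduli space is zero. They presented this as a step
towards the vanishing of $H^1(\Gamma,C^\infty(M))$ for $\SU(n)$ moduli spaces.
That vanishing is the hypothesis under which Andersen
\cite[Proposition~6]{And} shows that equivalent $\Gamma$-invariant star
products are related by a $\Gamma$-invariant equivalence.
Theorem~\ref{thm:coh} verifies the hypothesis in the coprime case in large
genus; it does not address the existence of such star products. The only
earlier result with smooth coefficients that we know of is for the gauge group
$\mathrm U(1)$ \cite{AV2}. The proofs in \cite{AV1,AV2} use a basis of
functions which is permuted by $\Gamma$, and no such basis is available for
$C^\infty(M)$.

Theorem~\ref{thm:rigid} belongs to the comparison of mapping class groups with
higher rank lattices. The action on moduli spaces is ergodic by work of
Goldman \cite{Gol3} and Pickrell and Xia \cite{PX}, and affine actions of
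higher rank lattices are locally rigid by Fisher and Margulis \cite{FiM}. The
latter proof uses property~(T) and partial hyperbolicity, neither of which
enters here. For mapping class groups, the closest result seems to be the
rigidity of the $\SU(2)$ quantum representations at prime level, due to
Godfard \cite{God}. Theorem~\ref{thm:rigid} may be viewed as a classical
counterpart, and our averaging over $G$ was suggested by the role of Ocneanu
rigidity in that work.

Several other ideas are borrowed. The passage from cohomology to rigidity goes
back to Weil \cite{Weil}; see \cite{Sto} for fixed points and \cite{Fis} for a
Nash--Moser version for diffeomorphism groups. Expansion of covectors is used
to bound essential spectra by DeWitt and Dolgopyat \cite{DD}. Our connectivity
condition is modelled on the invariant of \cite{BNS}, and it replaces the
theorem on almost invariant colorings \cite{Vil} used in \cite{AV1}. Removing
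obstructions by means of commuting elements is the higher rank trick of
\cite{KS}, and replacing twists by twist flows is the method of
\cite{Gol3,GX}. Lemma~\ref{lem:handle} is a linear version of a pigeonhole
argument of Dunfield and Thurston \cite{DT}.

\section{Curves, twists and tangent vectors}

\subsection{Arcs and subsurfaces}

We use an interval $I\subset\partial\Sigma$ as base point for
$\pi=\pi_1(\Sigma)$. An \emph{arc} is an embedded arc $x$ with endpoints
$x^-<x^+$ in $I$, oriented from $x^-$ to $x^+$ and identified with its class
in $\pi$. A \emph{standard system} consists of disjoint arcs
$a_1,b_1,\dots,a_g,b_g$ with
\[
a_1^-<b_1^-<a_1^+<b_1^+<a_2^-<\dots<b_g^+ .
\]
The group $\Gamma$ acts transitively on standard systems, and we fix one. It
is a free basis of $\pi$, and the boundary is
$\partial=\prod a_ib_i\inv a_i\inv b_i$. We call $(a_i,b_i)$ the $i$'th
\emph{handle}. Let $H_r$ be a model surface of genus $r$ with one boundary
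component and a standard system. For $J\subset\{1,\dots,g\}$, the handles in
$J$ span a subsurface $\Sigma_J\cong H_{|J|}$. After a change of standard
system, $\Sigma$ is the boundary connected sum $\Sigma_J\bs H_{g-|J|}$.

The group $\Gamma$ is finitely presented, is perfect for $g\geq3$, and is
generated by the mapping class groups of the $\Sigma_{\{i,i+1\}}$ \cite{FM}.
We choose a finite generating set for the mapping class group of $H_2$, and
let $S$ be the union of its copies in these subsurfaces. A \emph{curve} is an
oriented simple closed curve. We write $\tau_\alpha$ for the right Dehn twist
in $\alpha$, and $F\setminus\alpha$ for a surface $F$ cut along $\alpha$.

\subsection{The moduli space}\label{sec:moduli}

Let $\mathcal R$ be the connected real analytic manifold of homomorphisms
$\rho\colon\pi\to G$ with $\rho(\partial)=\zeta$. All of them are irreducible,
and $M=\mathcal R/G$. The action is $\gamma\rho=\rho\circ\gamma\inv$, and
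functions and tensors are acted on by push-forward. A cocycle on $\Gamma$
satisfies $u(\gamma\gamma')=u(\gamma)+\gamma u(\gamma')$.

The homology and cohomology of a subsurface $F$ are always taken with
coefficients in $\g=\mathfrak{su}(n)$, twisted by $\Ad\rho$. The tangent space
$T_\rho M$ consists of the classes $v\in H^1(\Sigma)$ with $v(\partial)=0$. It
is the first cohomology of the capped-off surface, and the symplectic form
$\omega$ is the cup product \cite{Gol1}. The trace function
$t_\alpha(\rho)=\tr\rho(\alpha)$ satisfies $\gamma t_\alpha=t_{\gamma\alpha}$
and $dt_\alpha(v)=\tr(v(\alpha)\rho(\alpha))$.

We use two standard facts. First, if $F$ is connected and $\rho$ is
irreducible on $F$, then $H^2(F,\partial F)=H_0(F)=0$. Hence the map recording
the holonomies along a collection of disjoint curves or arcs is a submersion
at $\rho$, provided the complement is connected and $\rho$ is irreducible on
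it. Second, for $r\geq1$ the boundary holonomy map $G^{2r}\to G$ of $H_r$ is
onto and has connected fibers \cite[Theorem~7.2]{AMM}.

An element of $G$ is \emph{regular} if its eigenvalues are distinct, and
\emph{generic} if it generates a dense subgroup of a maximal torus. We call
$\rho$ generic if it is irreducible on every one-holed torus and every
non-separating curve has generic holonomy. Almost every $\rho$ is generic.

One may \emph{twist} $\rho$ along a curve $\beta$ by cutting and regluing with
an element of the centralizer of $\rho(\beta)$. The infinitesimal twist by
$z\in\g$ is Poincar\'e dual to the cycle $\beta\otimes z$. We write $X_\beta$
for either of the two vector fields obtained when $z$ is the gradient of
$\operatorname{Re}\tr$ or $\operatorname{Im}\tr$ at $\rho(\beta)$. Up to sign,
these are the Hamiltonian vector fields of $\operatorname{Re}t_\beta$ and
$\operatorname{Im}t_\beta$ \cite{Gol2}. The Dehn twist $\tau_\beta$ acts by
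twisting with the holonomy itself. So if $\rho(\beta)$ is generic, the flow
lines of $X_\beta$ through $\rho$ lie in the closure of the
$\tau_\beta$-orbit. In particular, $X_\beta$ kills smooth
$\tau_\beta$-invariant functions at such points.

\subsection{Growth under twists}

We norm $H^1(F)$ by taking the maximum of a cocycle over a fixed finite
generating set of $\pi_1F$, and then the infimum over the class. On $TM$ this
is equivalent to a Riemannian norm.

\begin{lemma}\label{lem:growth}
Let $\alpha$ be a non-separating curve in $F$, and let $\rho_0$ be irreducible
on $F\setminus\alpha$. There are $c,C>0$ such that
\[
|\tau_\alpha^mv|\geq cm\,|dt_\alpha(v)|-C|v|
\]
for all $m\geq0$, all $\rho$ near $\rho_0$ and all $v\in H^1(F)$.
\end{lemma}

\begin{proof}
Choose loops $a$ along $\alpha^{\pm1}$ and $b$ crossing it once, so that
$\tau_\alpha^{-m}$ fixes $\pi_1(F\setminus\alpha)$ and sends $b$ to $a^mb$.
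The cocycle $v_m=\tau_\alpha^mv$ agrees with $v$ on
$\pi_1(F\setminus\alpha)$, and
\[
v_m(b)=\sum_{0\leq i<m}\Ad_{\rho(a)}^iv(a)+\Ad_{\rho(a)}^mv(b).
\]
Hence $|\tr(\rho(a)v_m(b))|\geq m|dt_\alpha(v)|-C|v|$. Suppose that
subtracting the coboundary of $x\in\g$ from $v_m$ realizes the norm of its
class. This coboundary is $O(|\tau_\alpha^mv|+|v|)$ on generators of
$\pi_1(F\setminus\alpha)$. By irreducibility the same bound holds for $x$, and
therefore for $v_m(b)$.
\end{proof}

Call a curve $\alpha$ \emph{active} for $v$ if $dt_\alpha(v)\neq0$.

\begin{lemma}\label{lem:positive}
If $\alpha$ and $\alpha'$ are disjoint and active for $v\in T_\rho M$, then
$|\tau_\alpha^m\tau_{\alpha'}^{m'}v|\to\infty$ as $m+m'\to\infty$ with
$m,m'\geq0$.
\end{lemma}

\begin{proof}
Take positively oriented coordinates $(\psi,\chi)\in\R/\mathbb Z\times[0,1]$
on an annulus around $\alpha$. Represent $v$ by a closed $1$-form $\nu$ which
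equals $z\,d\psi$ on the annulus, with $z$ fixed by the holonomy. Then
$z\neq0$, since $\alpha$ is active. The centralizer of $z$ is connected, so we
may take the connection to be $d+a\,d\psi$ on the annulus, with $[a,z]=0$. Do
the same for $\alpha'$.

For one sign $\epsilon$, the mapping class $\tau_\alpha^m\tau_{\alpha'}^{m'}$
adds $\epsilon(ma\,d\chi+m'a'd\chi')$ to the connection and
$\epsilon(mz\,d\chi+m'z'd\chi')$ to $\nu$. The form $\nu$ itself is still
closed for the new connection. It defines a tangent vector whose norm is
bounded independently of $m,m'$, because parallel transport is unitary. The
symplectic pairing of this vector with $\tau_\alpha^m\tau_{\alpha'}^{m'}v$ is
$\pm(m|z|^2+m'|z'|^2)$.
\end{proof}

\section{Trivial handles}\label{sec:handles}

\begin{lemma}\label{lem:handle}
Given $m,k,r$, there is an $h$ with the following property. Let
$\Theta\colon\pi_1H_h\to\GL_m(\C)$ be a homomorphism. Let $P$ be a polynomial
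of degree at most $k$ in the entries of $2r$ matrices and their inverses, with
$P(1,\dots,1)\neq0$. Then there is a based embedding $H_r\to H_h$, from a
finite list independent of $\Theta$ and $P$, such that $P$ does not vanish on
the values of $\Theta$ at the standard generators of $H_r$.
\end{lemma}

\begin{proof}
Dividing $H_h$ into $r$ consecutive blocks and treating one pair of variables
at a time, we may assume $r=1$. Let $\Xi$ be the representation of $\pi_1H_h$
on $(\C\oplus\C^m\oplus(\C^m)^*)^{\otimes k}$, and let $D$ be the dimension of
the endomorphism algebra of this space. Then $P(\Theta(a),\Theta(b))$ is a
linear function of $\Xi(a)\otimes\Xi(b)$. Take $h>2D$, and put
$p_j=\Xi(a_1\cdots a_j)$ and $q_j=\Xi(b_1\cdots b_j)$, with $p_0=q_0=1$.

For all but at most $D$ indices $i\in\{1,\dots,h\}$, the element $p_i\inv$ is
in the span of the $p_j\inv$ with $j<i$. For all but at most $D$ indices,
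$q_{i-1}$ is in the span of the $q_j$ with $j\geq i$. Choose $i$ with both
properties. Then $1\otimes1$ is a linear combination of the elements
\[
\Xi(a_j\cdots a_i)\otimes\Xi(b_i\cdots b_{j'}),\qquad j\leq i\leq j'.
\]
So $P$ is non-zero on one of the pairs $(a_j\cdots a_i,\ b_i\cdots b_{j'})$.
Each such pair consists of disjoint arcs with endpoints
$a_j^-<b_i^-<a_i^+<b_{j'}^+$, so it defines an embedding of $H_1$.
\end{proof}

For a connected surface $Q$ with boundary, we can picture $Q\bs H_r$ as $Q$
with $r$ small discs replaced by one-holed tori. The \emph{collapse map}
$Q\bs H_r\to Q$ kills $\pi_1H_r$. An ambient isotopy of $Q$ moves any $r$
points to the centers of the discs, and two arcs crossing in a disc can be
replaced by disjoint arcs in the torus. Hence a generic immersion of a graph
in $Q$ with $r$ double points is homotopic to the collapse of an embedding in
$Q\bs H_r$.

\begin{lemma}\label{lem:span}
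There is a number $g_1=g_1(n)\geq3n^2$ with the following property. Let $F$ be
a connected surface of genus at least $g_1$ with one, two or three boundary
components. Let $\rho\colon\pi_1F\to G$ be irreducible, and let
$v,v'\in H^1(F)$ be non-zero. Then there is a non-separating curve $\alpha$,
active for $v$, such that $\rho$ is irreducible and $v'$ is non-zero on
$F\setminus\alpha$. For fixed $F$, the curve can be taken from a finite list.
\end{lemma}

By duality, the differentials of the traces of the curves so obtained span the
dual of $H^1(F)$. Equivalently, the cycles defining the corresponding fields
$X_\alpha$ span $H_1(F)$.

\begin{proof}
We first recall why $dt_w(v)\neq0$ for some $w\in\pi_1F$. The elements
$(1+\epsilon v(w))\rho(w)$ span a subalgebra of
$M_n(\C[\epsilon]/\epsilon^2)$ which maps onto $M_n(\C)$. The kernel is $0$ or
$\epsilon M_n(\C)$. If it were $0$, the subalgebra would be the graph of a
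derivation, necessarily inner, and $v$ would be a coboundary. So the kernel is
$\epsilon M_n(\C)$, and the $\epsilon$-coefficient of the trace does not
vanish on the subalgebra.

Now put $\Theta=(1+\epsilon v+\epsilon'v')\rho$, where all products of
$\epsilon$ and $\epsilon'$ are zero. This is a linear representation whose
image spans an algebra of dimension at most $3n^2$. The algebra is therefore
spanned by words of length at most $3n^2$ in at most $3n^2$ of the standard
generators of $\pi_1F$. Among these words we find $w,w',w_1,\dots,w_{n^2}$
such that $dt_w(v)\neq0$, $dt_{w'}(v')\neq0$, and the $\rho(w_i)$ form a basis
of $M_n(\C)$. Write $F=Q\bs H_h$, where $Q$ has genus $3n^2$ and carries these
words.

Immerse in $Q$ the disjoint union of a circle representing $w$ and a rose with
petals $w',w_1,\dots,w_{n^2}$. Remove the double points as above, and let the
circle run through one further handle. We obtain in $Q\bs H_r$ a
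non-separating curve $\alpha$ and a rose disjoint from it, with petals
$\tilde w',\tilde w_i$, which collapse to the given ones. With $\Theta$ fixed
on $Q$, the product
\[
P=dt_\alpha(v)\cdot dt_{\tilde w'}(v')\cdot
\det\bigl(\rho(\tilde w_1),\dots,\rho(\tilde w_{n^2})\bigr)
\]
is a polynomial in the values of $\Theta$ on the generators of $H_r$. It is
non-zero when these values are all $1$. There are only finitely many
possibilities for $Q$ and the words, so $r$ and the degree of $P$ are bounded
in terms of $n$. If $h$ is large, Lemma~\ref{lem:handle} gives an embedding of
$H_r$ in $H_h$ for which $P\neq0$. All choices were made from finite lists.
\end{proof}

\begin{lemma}\label{lem:chain}
Fix curves $\alpha,\alpha'$ in $H_q$. If $g$ is large enough, the following
holds for every $J$ with $|J|=q$ and every $v\in TM$. If the copies of
$\alpha$ and $\alpha'$ in $\Sigma_J$ are active for $v$, then they are joined
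by a sequence of active curves in which consecutive curves are disjoint.
\end{lemma}

\begin{proof}
Put $Q=H_q$ and let $\alpha,\alpha'$ cross in $r$ points. Resolving the
crossings gives disjoint curves $\alpha^\sharp,\alpha'^\sharp$ in $Q\bs H_r$.
The curve $\alpha^\sharp$ is disjoint from a parallel curve $\alpha^\flat$
which passes to the left of the discs. The curves $\alpha$ and $\alpha^\flat$
both avoid the discs, and they are isotopic in $Q$. A generic isotopy between
them crosses the discs one at a time, and the curves just before and just
after a crossing can be made disjoint. The same applies to $\alpha'$.

We thus get curves $\alpha=\alpha_0,\dots,\alpha_m=\alpha'$ in $Q\bs H_r$,
consecutive ones disjoint, each of which collapses to $\alpha$ or $\alpha'$.
Write $\Sigma=\Sigma_J\bs H_{g-q}$, and apply Lemma~\ref{lem:handle} to
$\Theta=(1+\epsilon v)\rho$ and $P=\prod_i dt_{\alpha_i}(v)$.
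\end{proof}

\section{High frequencies}\label{sec:high}

\subsection{Escaping to infinity}

Let a group $\Gamma$ with a finite presentation $\langle S\mid R\rangle$ act
smoothly on a closed Riemannian manifold $M$. In the Cayley graph, $\gamma$ is
joined to $s\gamma$ for $s\in S$. For a non-zero covector $\xi$, let
$\Gamma_\xi$ be the subgraph spanned by the $\gamma$ with
$|\gamma\xi|>2|\xi|$.

We say that the action \emph{escapes consistently} if there are finitely many
closed conic sets $U_j$, whose interiors cover $T^*M\setminus0$, and elements
$\gamma_j\in\Gamma$, with the following property. Whenever $s\in S$,
$\xi\in U_i$ and $s\xi\in U_j$, the vertices $\gamma_i$ and $\gamma_js$ lie in
one component of $\Gamma_\xi$.

\begin{proposition}\label{prop:escape}
For $g$ large in terms of $n$, the action of the mapping class group on the
moduli space escapes consistently.
\end{proposition}

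\begin{proof}
Identify covectors with vectors by $\omega$, and let $v\neq0$. If $\alpha$ is
active for $v$, Lemma~\ref{lem:positive}, applied to $\alpha$ and a parallel
copy, shows that all high powers of $\tau_\alpha$ lie in one component
$e(\alpha)$ of $\Gamma_v$. Here and below, left multiplication by a fixed
element is realized by a fixed word, along which norms change by a bounded
factor. If $\alpha$ and $\alpha'$ are disjoint and active, then
$e(\alpha)=e(\alpha')$. Indeed, for large $m$ the same lemma lets us go from
$\tau_\alpha^m$ to $\tau_\alpha^m\tau_{\alpha'}^m$ and on to
$\tau_{\alpha'}^m$ inside $\Gamma_v$.

Let $\mathcal L$ be the finite list of Lemma~\ref{lem:span} for $F=H_{g_1}$.
By the first part of the proof of that lemma, there is a $J$ with $|J|=g_1$
such that $\rho$ is irreducible and $v$ is non-zero on $\Sigma_J$. Hence the
copy in $\Sigma_J$ of some member of $\mathcal L$ is active and has
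irreducible complement. By compactness and Lemma~\ref{lem:growth}, we obtain
finitely many sets $U_j$ and such curves $\alpha_j$, active on $U_j$, with the
following property. For any $L$ there is an $m_0$ such that
$|\tau_{\alpha_j}^mv|>L|v|$ for $v\in U_j$ and $m\geq m_0$. Put
$\gamma_j=\tau_{\alpha_j}^{m_0}$, for a large $L$.

Let $v\in U_i$ and $sv\in U_j$. If $L$ is large enough, then
$\gamma_i\in e(\alpha_i)$, and the elements
$\tau_{\alpha_j}^ms=s\tau_{s\inv\alpha_j}^m$ with $m\geq m_0$ all lie in one
component of $\Gamma_v$. Letting $m\to\infty$, we see that
$\gamma_js\in e(s\inv\alpha_j)$. The curves $\alpha_i$ and $s\inv\alpha_j$ lie
in some $\Sigma_J$ with $|J|=2g_1+2$. As a pair of curves in $H_{2g_1+2}$,
they belong to a finite set which depends only on $n$. So for large $g$,
Lemma~\ref{lem:chain} gives $e(\alpha_i)=e(s\inv\alpha_j)$.
\end{proof}

\subsection{Sobolev estimates}

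In the rest of this section we consider any action which escapes consistently.
Let $E$ be an equivariant vector bundle, and let $V$ be the space of its
smooth sections or the space $W^k$ of its sections with $k$ derivatives in
$L^2$. A cochain $c\in V^S$ assigns the value $\gamma\inv c(s)$ to the edge
from $\gamma$ to $s\gamma$, and by summation a value $c(p)$ to each edge path
$p$. Define
\[
V\xrightarrow{d_0}V^S\xrightarrow{d_1}V^R
\]
by $(d_0f)(s)=f-s\inv f$, and by letting $d_1c$ be the values of $c$ on the
relator loops at $1$. This complex computes $H^0(\Gamma,V)$ and
$H^1(\Gamma,V)$. The value of $c$ on any closed path is a finite signed sum of
translates of components of $d_1c$.

\begin{proposition}\label{prop:fredholm}
The group $H^1(\Gamma,C^\infty(M,E))$ is finite-dimensional. Suppose that it
vanishes and that $E$ has no non-zero smooth invariant section. Then for all
large $k$, the map $d_0$ is injective on $W^k$ with closed range $B$, and
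$\|c\|_k\leq C\|d_1c\|_k$ for all cochains $c$ orthogonal to $B$.
\end{proposition}

\begin{proof}
We use the standard pseudodifferential calculus \cite[Chapter~18]{Hor}. Let
$A$ have order zero, and suppose that $|\gamma\xi|>2|\xi|$ on its
microsupport. Let $\Lambda$ be an invertible elliptic operator with principal
symbol $|\xi|$. Then $\Lambda^kA\gamma\inv\Lambda^{-k}\gamma$ has order zero
and principal symbol $a(\xi)|\xi|^k/|\gamma\xi|^k$, where $a$ is that of $A$.
Hence the essential norm of $A\gamma\inv$ on $W^k$ satisfies
\begin{equation}\label{eq:ess}
\|A\gamma\inv\|_{\mathrm{ess}}\leq C_\gamma\,2^{-k}\sup|a|,
\end{equation}
with $C_\gamma$ independent of $k$.

We also need a regularity principle.
\begin{quote}
$(*)$ If $\Phi$ has essential norm less than $1$ on both $W^k$ and $W^{k+1}$,
and $f\in W^k$ satisfies $(1-\Phi)f\in W^{k+1}$, then $f\in W^{k+1}$.
\end{quote}
Indeed, $1-\Phi$ has index zero on both spaces. The dense inclusion
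$W^{k+1}\subset W^k$ is injective on kernels and surjective on cokernels, so
it is bijective on both.

Choose operators $A_j$ of order zero, with microsupport in $U_j$, such that
$\sum A_j=1$. Choose paths $p_j$ from $1$ to $\gamma_j$, and put
$Kc=\sum A_jc(p_j)$. Then
\[
Kd_0=1-\Phi_0,\qquad \Phi_0=\sum A_j\gamma_j\inv .
\]
With $A_j^s=s\inv A_js$ we have
\[
(c-d_0Kc)(s)=\sum_{i,j}A_iA_j^s\bigl(c(s)+c(p_js)-c(p_i)\bigr).
\]
The expression in parentheses is the value of $c$ on a path from $\gamma_i$ to
$\gamma_js$. The microsupport of $A_iA_j^s$ lies in $U_i\cap s\inv U_j$. By
hypothesis and compactness, we can write $A_iA_j^s$ as a finite sum of
operators $A$ such that one path $q$ from $\gamma_i$ to $\gamma_js$ lies in
$\Gamma_\xi$ for every $\xi$ in the microsupport of $A$. Replacing the
original path by $q$ changes the value by a linear expression in $d_1c$. This
gives
\begin{equation}\label{eq:homotopy}
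d_0K+K'd_1=1-\Phi_1,
\end{equation}
where $K$ and $K'$ are bounded on every $W^k$, and the entries of $\Phi_1$ are
finite sums of operators as in \eqref{eq:ess}. For large $k$, both $\Phi_0$
and $\Phi_1$ have essential norm less than $\frac12$.

By \eqref{eq:homotopy}, $\Phi_1$ preserves the closed subspace $Z=\ker d_1$ of
$(W^k)^S$, and $(1-\Phi_1)Z\subset B$. The restriction of $\Phi_1$ to $Z$ also
has essential norm less than $\frac12$. So $Z=Z_0+(1-\Phi_1)Z$, where $Z_0$ is
the finite-dimensional generalized eigenspace for the eigenvalue $1$. By
$(*)$, the elements of $Z_0$ are smooth. Again by $(*)$, if $f\in W^k$ and
$d_0f$ is smooth, then $f$ is smooth. Hence $Z_0$ maps onto
$H^1(\Gamma,C^\infty(M,E))$.

Under the additional hypotheses we conclude that $Z=B$, which is thus closed,
and that $d_0$ is injective. For $c$ orthogonal to $B$, pairing
\eqref{eq:homotopy} with $c$ gives
$\|c\|_k\leq C\|d_1c\|_k+\|\Phi_1c\|_k$. So $d_1$ has closed range on
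$B^\perp$. Being injective there, it is bounded below.
\end{proof}

\subsection{From cohomology to rigidity}

\begin{proposition}\label{prop:rigid}
If the action escapes consistently and
$H^0(\Gamma,\Vect(M))=H^1(\Gamma,\Vect(M))=0$, then it is locally rigid in the
sense of Theorem~\ref{thm:rigid}.
\end{proposition}

\begin{proof}
Take $E=TM$, fix a large $k>\frac12\dim M+2$, and put $l=k+2$. We seek a fixed
point of the action $\Psi_\gamma(\varphi)=\sigma(\gamma)\varphi\gamma\inv$ on
maps $\varphi=\exp Y$, with $Y\in W^k$ small. In the coordinate $Y$, the map
$\Psi_\gamma$ is the linear operator $\gamma$ followed by composition with a
smooth fiber-preserving map. It is therefore $C^1$ on $W^k$. Given
$\epsilon>0$ and finitely many $\gamma$, there is a ball around $0$ on which
each $\Psi_\gamma-\gamma$ is $\epsilon$-Lipschitz, for all $\sigma$ close
enough to the standard action in $C^l$. Moreover $\Psi_\gamma(0)\to0$ as
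$\sigma$ approaches the standard action.

Put $e(s)=Y-\Psi_{s\inv}Y$. Since $d_0\colon W^k\to B$ is an isomorphism, the
contraction principle gives a small $Y$ for which $e$ is orthogonal to $B$.
Along the edge from $\gamma$ to $s\gamma$ we have
\[
\Psi_{\gamma\inv}Y-\Psi_{(s\gamma)\inv}Y=\gamma\inv e(s)+O(\epsilon\|e\|_k).
\]
The left-hand sides sum to zero around each relator, so
$\|d_1e\|_k\leq C\epsilon\|e\|_k$. For small $\epsilon$,
Proposition~\ref{prop:fredholm} gives $e=0$. Thus $\varphi$ is a conjugacy of
class $W^k$, and it is $C^1$-close to the identity.

To see that $\varphi$ is smooth, embed $M$ in a Euclidean space and regard
$d\varphi$ as a vector-valued $1$-form. Differentiating
$\varphi=\sigma(\gamma_j)\inv\varphi\gamma_j$ gives
$d\varphi=b_j\,\gamma_j\inv d\varphi$. Here $b_j$ is a matrix function with
the same Sobolev regularity as $\varphi$, and its supremum is bounded
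uniformly in $\sigma$. Hence $d\varphi$ is fixed by
$\Phi=\sum A_jb_j\gamma_j\inv$. Suppose that $\varphi$ is of class $W^m$,
$m\geq k$. Approximating $b_j$ in $W^m$ by smooth functions and using
\eqref{eq:ess}, we see that $\Phi$ has essential norm at most $C2^{-m}$ on
$W^{m-1}$ and on $W^m$, with $C$ independent of $m$, $k$ and $\sigma$. If $k$
was chosen large enough, $(*)$ gives $d\varphi\in W^m$. By induction,
$\varphi$ is smooth.
\end{proof}

\section{A single twist}\label{sec:twist}

We return to the mapping class group, take $g$ large, and fix a cocycle
$u\colon\Gamma\to\Vect(M)$. We want a vector field $Y$ with
$\gamma Y-Y=u(\gamma)$. In this section we construct the functions which
should be the derivatives $Yt_\alpha$. For a non-separating curve $\alpha$,
let $M_\alpha\subset M$ be the open set where $\rho$ is irreducible on
$\Sigma\setminus\alpha$, and let $M_\alpha^\reg$ be the part of it where
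$\rho(\alpha)$ is regular.

\begin{proposition}\label{prop:y}
There are functions $y_\alpha\in L^2_\loc(M_\alpha)$, smooth on
$M_\alpha^\reg$, one for each non-separating curve, with the following
properties.
\begin{enumerate}
\item[(a)] $\gamma y_\alpha-y_{\gamma\alpha}=u(\gamma)t_{\gamma\alpha}$ for
all $\gamma\in\Gamma$.
\item[(b)] Let $\rho\in M_\alpha$ with $\rho(\alpha)$ generic. If a continuous
section $Y$ of $TM$ over the closure of the $\tau_\alpha$-orbit of $\rho$
satisfies $\tau_\alpha Y-Y=u(\tau_\alpha)$, then $Yt_\alpha=y_\alpha$ at
$\rho$.
\item[(c)] Let $\beta$ be a non-separating curve in $\Sigma\setminus\alpha$.
On the open set where $\rho$ is irreducible on
$\Sigma\setminus(\alpha\cup\beta)$, the distributions $X_\beta^ky_\alpha$,
$k\geq0$, are locally square integrable.
\end{enumerate}
\end{proposition}

Fix $\alpha$, and write $\tau=\tau_\alpha$. Let $\T\subset G$ be the diagonal
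torus and $\mathfrak t$ its Lie algebra. Let $\widetilde M$ be the space of
points of $M_\alpha$ together with an ordered orthogonal splitting of the flat
bundle along $\alpha$ into parallel lines. The holonomy in this splitting is a
map $\theta\colon\widetilde M\to\T$.

Since $\rho\mapsto\rho(\alpha)$ is a submersion over $M_\alpha$, the space
$\widetilde M$ is a manifold, $\theta$ is a submersion, and the projection
$\widetilde M\to M_\alpha$ is locally induced from the conjugation map
$G/\T\times\T\to G$. So the projection is proper, and it restricts to a finite
covering $\widetilde M^\reg\to M_\alpha^\reg$. The inverse of its differential
is locally $O(1/\delta)$, where $\delta$ is the least distance between two
eigenvalues of $\rho(\alpha)$. By Weyl's integration formula,
$1/\delta\in L^2_\loc(M_\alpha)$.

Twisting along $\alpha$ is an action of $\T$ on $\widetilde M$. It is locally
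free, because $\rho$ is irreducible on $\Sigma\setminus\alpha$. We write
$z^\#$ for the vector field generated by $z\in\mathfrak t$. The stabilizer
$\Gamma_\alpha$ of $\alpha$ commutes with $\T$, and both groups preserve
$\theta$. With a suitable sign convention $\tau p=\theta(p)p$, and hence
\begin{equation}\label{eq:shear}
D\tau(v)=\theta(p)_*\bigl(v+d\theta(v)^\#\bigr),\qquad v\in T_p\widetilde M,
\end{equation}
where $d\theta$ is regarded as $\mathfrak t$-valued. A function $f$ has
Fourier components $f_\lambda$, indexed by the characters of $\T$, with
$f_\lambda(tp)=t^\lambda f_\lambda(p)$. Thus
$\tau f_\lambda=\theta^{-\lambda}f_\lambda$. The $\T$-average of a function or
tensor is denoted by a bar.

\begin{lemma}\label{lem:divide}
Let $h$ be smooth on a $\T$-invariant open set $U\subset\widetilde M$. Suppose
that for each $\lambda\neq0$, the component $h_\lambda$ vanishes at the
regular points where $\theta^\lambda=1$. Put
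$f_\lambda=h_\lambda/(\theta^{-\lambda}-1)$. Then
$\sum_{\lambda\neq0}f_\lambda$ converges to a smooth function on the regular
part of $U$, and $\sum_{\lambda\neq0}|\lambda|^k|f_\lambda|$ is locally
$O(1/\delta)$ on $U$ for every $k$.
\end{lemma}

\begin{proof}
On compact sets, all derivatives of $h_\lambda$ decay rapidly in $\lambda$.
Use local coordinates which include the logarithm of $\theta$. The function
$\theta^{-\lambda}-1$ has simple zeros along a family of parallel hyperplanes.
On the regular set, division therefore costs one derivative and a power of
$|\lambda|$. This proves the first claim.

For the second, let $d$ be the distance from a point to the nearest of these
hyperplanes. Then $|\theta^{-\lambda}-1|\geq cd$, and only small $d$ matters.
If the hyperplane consists of non-regular points, then $\delta\leq Cd$.
Otherwise $h_\lambda$ vanishes on it, and
$|h_\lambda|\leq Cd\|h_\lambda\|_{C^1}$. In both cases
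$|f_\lambda|\leq C\|h_\lambda\|_{C^1}/\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:y}]
Lift $u$ to $\widetilde M^\reg$. For $\gamma\in\Gamma_\alpha$, put
$w(\gamma)=d\theta(u(\gamma))$. Since $\gamma$ commutes with $\tau$, we have
$(\tau-1)u(\gamma)=(\gamma-1)u(\tau)$. Applying $d\theta$ and taking Fourier
components, or averaging and using \eqref{eq:shear}, we obtain
\begin{align}
(\theta^{-\lambda}-1)\,w_\lambda(\gamma)&=(\gamma-1)\,w_\lambda(\tau),
\label{eq:nonzero}\\
w_0(\gamma)^\#&=(\gamma-1)\,\bar u(\tau).\label{eq:zero}
\end{align}

Let $\lambda\neq0$. We claim that $w_\lambda(\tau)$ vanishes on the
hypersurface $\theta^\lambda=1$ in $\widetilde M^\reg$. By \eqref{eq:nonzero},
it is $\Gamma_\alpha$-invariant there. Let $p$ be a point of the hypersurface,
and let $\beta$ be a non-separating curve in $\Sigma\setminus\alpha$ whose
complement in that surface is irreducible at $p$. The holonomies along
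$\alpha$ and $\beta$ can be varied independently near $p$. So the points with
generic $\rho(\beta)$ are dense in the hypersurface near $p$, and
$X_\beta w_\lambda(\tau)=0$ at $p$. By Lemma~\ref{lem:span}, the cycles
defining these $X_\beta$ span $H_1(\Sigma\setminus\alpha)$, which contains the
cycles $\alpha\otimes z$. Hence $z^\#w_\lambda(\tau)=0$ at $p$ for all
$z\in\mathfrak t$. As $\lambda\neq0$, the claim follows.

Next we claim that $\bar u(\tau)$ is tangent to the $\T$-orbits. By the
Mayer--Vietoris sequence, this means that its restriction $v$ to
$\Sigma\setminus\alpha$ is zero. Suppose that $v\neq0$ at $p$.
Lemma~\ref{lem:span} gives a non-separating $\beta$ in
$\Sigma\setminus\alpha$ which is active for $v$ and has irreducible
complement. The $\tau_\beta$-orbit of $p$ is then relatively compact in
$\widetilde M^\reg$. By \eqref{eq:zero}, $\tau_\beta^mv$ is the restriction of
the value of $\bar u(\tau)$ at $\tau_\beta^mp$, so it is bounded. This
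contradicts Lemma~\ref{lem:growth}.

We may therefore write $\bar u(\tau)=y_0^\#$, and define a smooth
$\mathfrak t$-valued function on $\widetilde M^\reg$ by
\[
y=y_0+\sum_{\lambda\neq0}\frac{w_\lambda(\tau)}{\theta^{-\lambda}-1}.
\]
Equations \eqref{eq:nonzero} and \eqref{eq:zero} give $(\gamma-1)y=w(\gamma)$
for $\gamma\in\Gamma_\alpha$. The construction commutes with the Weyl group,
so $y_\alpha=\tr(\theta y)$ descends to $M_\alpha^\reg$, and it satisfies (a)
for $\gamma\in\Gamma_\alpha$. The lift of $u(\tau)$ is locally $O(1/\delta)$,
and hence so is $y_0$. The remaining part of $y_\alpha$ is $O(1/\delta)$ by
Lemma~\ref{lem:divide}, applied to $h=u(\tau)t_\alpha$, which is smooth on all
of $\widetilde M$. Thus $y_\alpha\in L^2_\loc(M_\alpha)$.

In the situation of (b), the orbit closure lifts to a $\T$-orbit. Taking
Fourier components of $\tau Y-Y=u(\tau)$ along it, exactly as above, gives
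$d\theta(Y)=y$. This proves (b) for $\alpha$. Since $\Gamma$ is transitive on
non-separating curves, we may now define $y_{\gamma\alpha}$ by the formula in
(a). This is well defined, and then (a) holds for all curves. Property (b) is
transported by the affine action $Y\mapsto\gamma Y-u(\gamma)$.

For (c), use the space $\widetilde M$ and the Fourier decomposition belonging
to $\beta$. The open set in question is invariant under twisting along
$\beta$. By (a), $(\tau_\beta-1)y_\alpha=h$, where $h=u(\tau_\beta)t_\alpha$
is smooth. So $(y_\alpha)_\lambda=h_\lambda/(\theta^{-\lambda}-1)$ for
$\lambda\neq0$. This quotient is locally square integrable on the regular set,
which forces $h_\lambda$ to satisfy the hypothesis of
Lemma~\ref{lem:divide}. The field $X_\beta$ multiplies the $\lambda$'th
component by a function of $\theta$ of size $O(|\lambda|)$, and it kills the
zeroth component. By the lemma, $y_\alpha$ depends smoothly, as an element of
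$L^2_\loc$, on the time parameter of the flow of $X_\beta$.
\end{proof}

\section{Averaging over the gauge group}\label{sec:average}

Write $\Sigma=\Sigma_-\bs\Sigma_+$, where $\Sigma_-$ consists of the first
$g_1$ handles. Let $\Gamma_+$ be the mapping class group of $\Sigma_+$, and
let $\partial_\pm$ be the boundary loops. We assume that $\Sigma_+$ has genus
at least $g_1+5$. This section is devoted to the following statement.

\begin{proposition}\label{prop:partial}
For almost every $\rho\in M$ there is a vector $Y\in T_\rho M$ such that
$Yt_\alpha=y_\alpha(\rho)$ for all non-separating curves
$\alpha\subset\Sigma_+$.
\end{proposition}

\subsection{Fixing one side}

Fix a representation $\rho_-$ of $\pi_1\Sigma_-$, and let
$N\subset\mathcal R$ be the set of its extensions. Put $A_j=\rho_-(a_j)$ for
$2\leq j\leq2n^2+1$. For almost every $\rho_-$ the following hold.
\begin{enumerate}
\item[(i)] No non-empty proper subset of the eigenvalues of
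$\rho_-(\partial_-)\inv\zeta$ has product $1$.
\item[(ii)] Almost every point of $N$ is generic.
\item[(iii)] Any $n^2$ of the $A_j$ form a basis of $M_n(\C)$, and for every
$X\in G$ at least $n^2$ of the products $A_jX$ are regular.
\end{enumerate}
For the last assertion, note that the $n^2$-tuples which some $X$ makes
entirely non-regular form a set of dimension at most
$n^2(\dim G-1)+\dim G<n^2\dim G$. By Fubini's theorem, it suffices to prove
the proposition at the generic points of $N$, for such a $\rho_-$.

By (i), every point of $N$ is irreducible on $\Sigma_+$. So $N$ is a closed
connected manifold. It embeds in $M$ and is preserved by $\Gamma_+$. A vector
in $T_\rho M$ is tangent to $N$ when it restricts to zero on $\Sigma_-$. It is
then represented by a unique cocycle vanishing on $\pi_1\Sigma_-$.

By Lemma~\ref{lem:span}, real and imaginary parts of finitely many
$dt_\alpha$, with $\alpha\subset\Sigma_-$ non-separating, form a basis of the
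dual of $H^1(\Sigma_-)$ at $\rho_-$. They are independent on $T_\rho M$ for
$\rho\in N$, and the corresponding $y_\alpha$ are smooth near $N$. Choose a
smooth vector field $Y_0$ on $M$ such that the chosen parts of $Y_0t_\alpha$
and $y_\alpha$ agree on $N$. Replace $u(\gamma)$ by
$u(\gamma)-(\gamma-1)Y_0$, and every $y_\alpha$ by $y_\alpha-Y_0t_\alpha$.
This affects neither Proposition~\ref{prop:y} nor the statement to be proved.
By (a), the field $u(\gamma)$ is now tangent to $N$ for all
$\gamma\in\Gamma_+$. So for $x\in\pi_1\Sigma_+$ we have a smooth function
$u(\gamma)(x)\colon N\to\g$.

\begin{lemma}\label{lem:s}
There are smooth functions $s_x\colon N\to\g$, one for each non-separating arc
$x$ in $\Sigma_+$, such that
\begin{equation}\label{eq:s}
\gamma s_x-s_{\gamma x}=u(\gamma)(\gamma x),\qquad\gamma\in\Gamma_+.
\end{equation}
\end{lemma}

\begin{proof}
The group $\Gamma_+$ is transitive on these arcs. So it is enough to find
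$s_x$ for one $x$, satisfying \eqref{eq:s} for the $\gamma$ which fix $x$.
Each $a_jx$ is a non-separating curve, fixed by such $\gamma$ and disjoint
from the first handle. Thus $y_{a_jx}$ is smooth wherever $A_j\rho(x)$ is
regular, and there
\[
(\gamma-1)y_{a_jx}=\tr\bigl(A_j\,u(\gamma)(x)\,\rho(x)\bigr).
\]
Given $X_0\in G$, choose $n^2$ indices $j$ with $A_jX_0$ regular. For $X$ near
$X_0$, the map $\g\to\C^{n^2}$, $z\mapsto(\tr(A_jzX))_j$, has a real linear
left inverse $L(X)$ depending smoothly on $X$. Then $L(\rho(x))(y_{a_jx})_j$
solves the problem on the part of $N$ where $\rho(x)$ is near $X_0$. Since
$\rho(x)$ is $\gamma$-invariant, these solutions can be patched by a partition
of unity in $\rho(x)$.
\end{proof}

\begin{lemma}\label{lem:inv}
A smooth $\Gamma_+$-invariant function on $N$ is constant. Let $(x,x')$ be
either the first handle of $\Sigma_+$ or the pair of $a$-arcs of its first two
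handles. A smooth function on $N$ invariant under the stabilizer of $(x,x')$
in $\Gamma_+$ is a smooth function of $(\rho(x),\rho(x'))\in G^2$.
\end{lemma}

\begin{proof}
We prove the second statement; the first is the same argument with no arcs.
Let $f$ be the function, let $F$ be $\Sigma_+$ cut along $x$ and $x'$, and let
$\hol\colon N\to G^2$ be the holonomy map. Let $N'\subset N$ be the open set,
of full measure, where $\rho$ is irreducible on $F$. On $N'$ the map $\hol$ is
a submersion, and the tangent spaces of its fibers are
$H^1(F,\partial F)\cong H_1(F)$. By Lemma~\ref{lem:span}, they are spanned by
fields $X_\beta$ with $\beta\subset F$ non-separating. These fields kill $f$
at generic points, hence everywhere.

Every fiber of $\hol$ is connected. Indeed, it is compact, and recording the
remaining generators of the first two handles maps it onto $G^2$ with
connected fibers, by Section~\ref{sec:moduli}. By Sard's theorem and Fubini's
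theorem, almost every fiber is a manifold in which $N'$ is dense, so $f$ is
constant on it. Finally, $\hol$ maps $N'$ onto $G^2$: make the third handle
irreducible and use the fourth to adjust the boundary holonomy. As
$\hol|_{N'}$ is open, continuity shows that $f$ is constant on each of its
fibers. So $f$ is the pull-back of a smooth function on $N'$, and by density
on $N$.
\end{proof}

\subsection{Triangles}

A \emph{polygon} is an embedded disc in $\Sigma_+$ with connected complement,
which meets the boundary in disjoint subintervals of $I$, called its corners.
Number the corners from left to right, and let $e_{ij}$, $i<j$, be the arc in
the disc from corner $i$ to corner $j$. These arcs are non-separating, and
$e_{ij}e_{jk}=e_{ik}$.

A triangle is \emph{positive} or \emph{negative} according as the cyclic order
$123$ agrees with the orientation or not. By the classification of surfaces,
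$\Gamma_+$ is transitive on the triangles of each sign. The two pairs in
Lemma~\ref{lem:inv} are the sides $(e_{12},e_{23})$ of triangles of opposite
signs.

\begin{lemma}\label{lem:triangle}
The functions $s_x$ can be chosen so that
$s_{e_{13}}=s_{e_{12}}+\Ad_{\rho(e_{12})}s_{e_{23}}$ for every triangle.
\end{lemma}

\begin{proof}
For a triangle $\Delta$, put
$c_\Delta=s_{e_{12}}+\Ad_{\rho(e_{12})}s_{e_{23}}-s_{e_{13}}$. Since
$u(\gamma)$ is a cocycle on $\pi_1\Sigma_+$, equation \eqref{eq:s} gives
$\gamma c_\Delta=c_{\gamma\Delta}$. By Lemma~\ref{lem:inv}, there are smooth
maps $c^\pm\colon G^2\to\g$ such that
$c_\Delta=c^\pm(\rho(e_{12}),\rho(e_{23}))$ for all triangles of the given
sign. The four triangles in a quadrilateral satisfy
\begin{equation}\label{eq:quad}
c_{123}+c_{134}=\Ad_{\rho(e_{12})}c_{234}+c_{124}.
\end{equation}

Quadrilaterals exist with any cyclic order of the corners. To see this, attach
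a disc to a collar of $I$ in the prescribed order. The result has genus at
most one, and it can be completed to $\Sigma_+$ by a connected surface of
positive genus. The holonomies $X,X',X''$ of $e_{12},e_{23},e_{34}$ then take
all values in $G^3$ on $N$, because every element of $G$ is a commutator.

For the cyclic order $1234$ all four triangles are positive, and
\eqref{eq:quad} reads
\[
c^+(X,X')+c^+(XX',X'')=\Ad_Xc^+(X',X'')+c^+(X,X'X'').
\]
Integrating over $X''$ with respect to Haar measure, we get
\[
c^+(X,X')=\kappa(X)+\Ad_X\kappa(X')-\kappa(XX'),\qquad
\kappa(X)=\int_Gc^+(X,X'')\,dX''.
\]
Replace $s_x$ by $s_x-\kappa(\rho(x))$. This preserves \eqref{eq:s} and makes
$c^+=0$.

For the cyclic order $1324$, the triangles $124$ and $134$ are positive and
the other two are negative. So \eqref{eq:quad} becomes
$c^-(X,X')=\Ad_Xc^-(X',X'')$. The left side does not involve $X''$, so $c^-$
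is independent of its second argument. Then the left side does not involve
$X'$ either, so $c^-$ is a constant, fixed by $\Ad G$. Hence $c^-=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partial}]
For $\rho\in N$, let $Y$ be the cocycle on the free group $\pi_1\Sigma_+$
which equals $s_x$ on the standard generators $x$. Any two systems of disjoint
arcs cutting $\Sigma_+$ into a disc are related by a sequence of arc slides
\cite{ABP}; see also \cite{LOT}. An arc slide replaces two sides of a triangle
by two other sides of the same triangle, and every non-separating arc belongs
to such a system. By Lemma~\ref{lem:triangle}, $Y(x)=s_x$ for all
non-separating arcs $x$. Now \eqref{eq:s} says that $\gamma Y-Y=u(\gamma)$ on
$\pi_1\Sigma_+$ for $\gamma\in\Gamma_+$.

Since $u(\gamma)(\partial_+)=0$, the function $Y(\partial_+)$ is
$\Gamma_+$-invariant, so it is constant by Lemma~\ref{lem:inv}. As $\rho_-$ is
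irreducible, a cocycle on $\pi_1\Sigma_-$ can take any prescribed value on
$\partial_-$. We may thus extend $Y$ over $\pi_1\Sigma_-$ by one fixed
cocycle, in such a way that $Y(\partial)=0$. Then $Y$ is a smooth section of
$TM$ along $N$, with $\gamma Y-Y=u(\gamma)$ for $\gamma\in\Gamma_+$. Apply
Proposition~\ref{prop:y}(b) at the generic points of $N$.
\end{proof}

\section{Proofs of the main theorems}

We take $g_0(n)\geq3g_1+5$, large enough for Proposition~\ref{prop:escape}.

\begin{proof}[Proof of Theorem~\ref{thm:coh} for vector fields]
Let $u$ and $y_\alpha$ be as in Section~\ref{sec:twist}. We first find a
measurable primitive. Put $J_1=\{1,\dots,g-g_1\}$ and
$J_2=\{g_1+1,\dots,g\}$. Proposition~\ref{prop:partial} applies to
$\Sigma_{J_2}$, and by Proposition~\ref{prop:y}(a) also to its translate
$\Sigma_{J_1}$. At almost every $\rho$ we get classes in $H^1(\Sigma_{J_1})$
and $H^1(\Sigma_{J_2})$ which realize the $y_\alpha$. They agree on
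$\Sigma_{J_1\cap J_2}$, by Lemma~\ref{lem:span}. Since $\rho$ is irreducible
there, they glue to a unique class $Y\in H^1(\Sigma)$, which depends
measurably on $\rho$.

Let $s\in S$ be supported in the handles $i$ and $i+1$, and put
$e=sY-Y-u(s)$. If $J_1$ or $J_2$ contains exactly one of $i$ and $i+1$, delete
that index from it. The resulting intervals $J_1',J_2'$ still cover
$\{1,\dots,g\}$ and overlap, and $s$ preserves both $\Sigma_{J_1'}$ and
$\Sigma_{J_2'}$. By (a), $dt_\alpha(e)=0$ for all non-separating curves in
these subsurfaces. So $e$ vanishes on each of them, by Lemma~\ref{lem:span},
and $e=0$ by irreducibility on the overlap. Hence $\gamma Y-Y=u(\gamma)$ for
all $\gamma\in\Gamma$, almost everywhere. By (a), it follows that
$Yt_\alpha=y_\alpha$ for every non-separating curve.

We must check that $Y$ is tangent to $M$. The function $r=Y(\partial)$ is
defined almost everywhere on $\mathcal R$, and it is $G$-equivariant and
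$\Gamma$-invariant. For $w\in\pi$, some $\gamma\in\Gamma$ induces conjugation
by $w\inv$ on the fundamental group of the capped-off surface \cite{FM}. Then
$\gamma\rho$ is the conjugate of $\rho$ by $\rho(w)$, multiplied by a
character with values in the center of $G$. Since $\gamma$ acts trivially on
homology, $\gamma^n\rho$ is the conjugate of $\rho$ by $\rho(w)^n$. So
$r(\rho)$ commutes with $\rho(w)^n$ for all $w$. For generic $\rho$ it
therefore commutes with $\rho(a_1)$ and $\rho(b_1)$, and $r=0$.

It remains to show that $Y$ is smooth. Let $\rho\in M$ be arbitrary, let
$v\in T_\rho M$ be non-zero, and put $\xi=\omega(v,\cdot)$. By
Lemma~\ref{lem:span}, the space $T^*_\rho M$ is spanned by the real and
imaginary parts of finitely many $dt_\alpha$, where $\rho\in M_\alpha$ and $v$
is non-zero on $\Sigma\setminus\alpha$. Near $\rho$, the field $Y$ is a
combination of smooth vector fields whose coefficients are the real and
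imaginary parts of these $y_\alpha$. In particular it is square integrable
there.

For each such $\alpha$, apply Lemma~\ref{lem:span} to
$\Sigma\setminus\alpha$. We obtain a curve $\beta$ as in
Proposition~\ref{prop:y}(c) which is active for $v$, so one of the two fields
$X_\beta$ is elliptic at $\xi$. All the $X_\beta^ky_\alpha$ are locally square
integrable, so by microlocal elliptic regularity $\xi$ is not in the wave
front set of $y_\alpha$. Thus $Y$ has empty wave front set. It is smooth, and
$u$ is its coboundary.
\end{proof}

For functions we need the following result of Andersen and Villemoes
\cite{AV2}. If $g\geq3$ and $u$ is a cocycle with values in a unitary
representation of $\Gamma$, then $u(\tau_\alpha)$ is orthogonal to the
$\tau_\alpha$-invariant vectors, for every curve $\alpha$.

\begin{proof}[Proof of Theorem~\ref{thm:coh} for functions]
Let $u\colon\Gamma\to C^\infty(M)$ be a cocycle. The symplectic form
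identifies $1$-forms with vector fields, so there is a smooth $1$-form $\eta$
with $du(\gamma)=\gamma\eta-\eta$. The $2$-form $\Omega=d\eta$ is
$\Gamma$-invariant, and we claim that it is zero.

Fix a non-separating $\alpha$ and work on $\widetilde M^\reg$. By
\eqref{eq:shear}, $\tau$ acts on the $\lambda$'th Fourier component of
$\Omega$ as $\theta^{-\lambda}$ times a unipotent operator. So this component
vanishes for $\lambda\neq0$, and $\Omega=d\bar\eta$. The average
$\bar u(\tau)$ is the orthogonal projection of $u(\tau)$ onto the
$\tau$-invariant functions in $L^2(M)$, and it vanishes by the quoted result.
Hence $\tau\bar\eta=\bar\eta$. By \eqref{eq:shear} and the surjectivity of
$d\theta$, we get $\bar\eta(z^\#)=0$ for all $z\in\mathfrak t$. Cartan's
formula now gives $\Omega(z^\#,\cdot)=0$. Thus $\Omega(X_\alpha,\cdot)=0$ on a
dense subset of $M$, and so everywhere. The fields $X_\alpha$ span $TM$ by
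Lemma~\ref{lem:span}, which proves the claim.

Since $M$ is simply connected, $\eta=df$. The cocycle $u(\gamma)-(\gamma-1)f$
has constant values, so it is a homomorphism on the perfect group $\Gamma$,
and it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
A smooth invariant vector field is bounded, so it is zero by
Lemmas~\ref{lem:growth} and~\ref{lem:span}. The group $H^1(\Gamma,\Vect(M))$
vanishes by Theorem~\ref{thm:coh}, and the action escapes consistently by
Proposition~\ref{prop:escape}. Proposition~\ref{prop:rigid} now applies.
\end{proof}

\end{document}
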